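\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Stability of the Schubart orbit]{Uniqueness and stability of the Schubart orbit of the Newtonian three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Schubart's periodic orbit three bodies move on a line, and the middle one collides alternately with the other two. H\'enon found numerically that this orbit is unique and, for many masses, linearly stable. We prove without a computer that for masses $(1,m,1)$ it is linearly stable on the line for every $m>0$, and in space for every $m\ge1$. This includes three equal masses.

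It follows that the orbit is Lyapunov stable on the line for almost every $m$, and that for $m\geq1$ it continues to collision-free, linearly stable relative periodic orbits of the planar problem. We also prove existence and uniqueness for any number of bodies with arbitrary masses.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Point masses $m_1,\dots,m_N>0$ with positions $q=(q_i)$ attract each other according to
\begin{equation}\label{eq:nbody}
m_i\ddot q_i=\frac{\partial U}{\partial q_i},\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.
\end{equation}
We keep the center of mass at the origin. With $K=\frac12\sum m_i|\dot q_i|^2$, the energy is $E=K-U$ and the action is $\A(q)=\int (K+U)\,dt$.

Minimization of $\A$ has produced many periodic solutions of \eqref{eq:nbody}, but it has said little about their stability, which is one of the main open themes of the subject \cite{Mo24}. For comparable masses and away from perturbative regimes, the stability proofs that we know for non-homographic orbits all depend on numerical computation. Examples are those for the figure-eight \cite{Ro07,KS17} and for symmetric collision orbits of four bodies \cite{BOYSR}.

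One of the oldest such orbits was found numerically by Schubart \cite{Sc56} in 1956. Three equal masses move on a line, and the middle one bounces between the outer two. H\'enon \cite{He76,He77} continued it to arbitrary masses and into the plane. His computations showed just one orbit of this kind for each choice of masses. They also showed linear stability, under all spatial perturbations, for a large set of masses including equal ones. The stability on the line was explored further in \cite{HM93}.

Existence was proved by Moeckel \cite{Mo08} and Venturelli \cite{Ve08} for equal outer masses, and by Shibayama \cite{Sh11} for three arbitrary masses. Four-body analogues were obtained in \cite{OY11,Hu12}. As far as we know, neither the uniqueness nor the stability observed by H\'enon has been proved.

Our starting point is the method of monotone constraints, which Yu \cite{Yu17,Yu18} introduced to construct choreographies. The bodies are kept in order along an axis, so that only neighbors can meet. Unwanted collisions are removed by pulling two groups of bodies apart, and monotonicity is enforced by replacing a velocity with its absolute value. We use the outcome for a different purpose.

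{\em Between two collisions, one gap of the Schubart orbit only opens and the other only closes. So a small perturbation can be measured by how much it delays each gap. The difference of the two delays obeys a scalar oscillator equation whose coefficients have known signs. By symmetry, stability depends only on the signs of four numbers at a quarter of the period. Monotonicity and concavity of the gaps are enough to find these signs, although the orbit is not known explicitly.}

Let $N\ge3$ bodies lie on a line, with gaps $x_k=q_{k+1}-q_k$ for $1\le k<N$. Fix $T>0$, and put $t_k=0$ for odd $k$ and $t_k=2T$ for even $k$.

\begin{dfn}\label{dfn:sch}
A continuous path $q:[0,2T]\to\rr^N$ is a \textbf{Schubart orbit} if
\begin{enumerate}
\item[(i).] $x_k(t_k)=0$, and $x_k(t)>0$ for $t\ne t_k$;
\item[(ii).] $q$ solves \eqref{eq:nbody} on $(0,2T)$;
\item[(iii).] as $t\to0$ and as $t\to2T$, the velocity of the center of mass of each colliding pair, and that of each remaining body, tends to zero.
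\end{enumerate}
\end{dfn}

Reflecting time at $0$ and $2T$ gives a $4T$-periodic motion in which the colliding pairs bounce elastically.

\begin{thm}\label{thm:unique}
For every $N\ge3$, all positive masses and every $T>0$, there is exactly one Schubart orbit.
\end{thm}

Different values of $T$ give rescaled copies of the same orbit. So, up to scaling, time shift and reflection of the line, $N$ labeled bodies have exactly $N!/2$ Schubart orbits.

Now let $N=3$. After regularization of the binary collisions \cite{SM71}, the Schubart orbit is a periodic orbit of an analytic flow. Its variational equation in $\rr^3$ splits into one part along the line and two identical parts perpendicular to it. Fix the energy and the angular momentum to first order, and factor out time shifts and rotations. Each part is then two-dimensional, and one period acts on the three parts by matrices $M_\parallel,M_\perp,M_\perp\in SL(2,\rr)$. Their eigenvalues are all the nontrivial Floquet multipliers.

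\begin{dfn}
The orbit is \textbf{linearly stable on the line} if $M_\parallel$ is conjugate to a rotation. It is \textbf{linearly stable in space} if both $M_\parallel$ and $M_\perp$ are.
\end{dfn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $N=3$ and $(m_1,m_2,m_3)=(1,m,1)$.
\begin{enumerate}
\item[(a).] For every $m>0$, the Schubart orbit is linearly stable on the line.
\item[(b).] For every $m\ge1$, it is linearly stable in space.
\item[(c).] For almost every $m>0$, it is orbitally Lyapunov stable in the regularized collinear problem.
\item[(d).] For every $m\ge1$ and all small $J\neq0$, the planar problem has a collision-free relative periodic solution with angular momentum $J$ that is linearly stable in the plane. As $J\to0$ these solutions converge to the Schubart orbit.
\end{enumerate}
\end{thm}

\begin{rem}
The case $m=1$ of (b) is Schubart's original orbit, and (d) gives the beginning of the family computed in \cite{He76}. Numerically the orbit is unstable for some masses \cite{He77,HM93}, so a restriction on the masses is to be expected. We do not claim that the bound $m\ge1$ is optimal. Part (c) does not decide any particular value of $m$, and we prove nothing about nonlinear stability in the plane or in space.
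\end{rem}

Lemmas \ref{lm:pull} and \ref{lm:mono} adapt the deformations in \cite[Lemmas 2.2 and 2.3]{Yu18}. The convexity of $U$ on ordered collinear configurations is classical. The factorization of the monodromy by reversing symmetries is standard, and we use it as in \cite{Ro07}. The new step is the determination of the signs in Propositions \ref{prop:long} and \ref{prop:trans}.

\textbf{Notations:}
\begin{itemize}
\item $\ip{q}{q'}=\sum m_iq_iq_i'$ is the mass inner product, and $\nabla$ is its gradient;
\item $\rho=\operatorname{diag}(1,-1)$;
\item $\dl f$ is the first variation of a quantity $f$;
\item $C$ denotes positive constants.
\end{itemize}

\section{Deformation Lemmas under Order Constraints}\label{sec:lemma}

In this section we prove Theorem \ref{thm:unique} and the monotonicity of the gaps. Let
$$\Lambda=\Big\{q\in H^1([0,2T],\rr^N):\ \sum m_iq_i=0,\ x_k\ge0,\ x_k(t_k)=0\text{ for all }k\Big\}.$$
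We use the gaps as coordinates. Then $K$ is a positive definite quadratic form in the $\dot x_k$. Each gap vanishes somewhere, so $\A$ is coercive on the weakly closed set $\Lambda$. It is weakly lower semicontinuous, and it is finite at the path $x_k=|t-t_k|^{2/3}$. Hence it has a minimizer.

\begin{lm}\label{lm:pull}
Every minimizer of $\A$ in $\Lambda$ is a Schubart orbit.
\end{lm}

\begin{proof}
Fix $k$ and let $\varphi=|t-t_k|$. Pull the first $k$ bodies away from the others by replacing $x_k$ with $x_k+\ep\varphi$, where $0<\ep\le1$. The new path lies in $\Lambda$, no mutual distance has decreased, and $\int K$ has changed by at most $C\ep$. Minimality gives
$$m_km_{k+1}\int_0^{2T}\frac{\varphi\,dt}{x_k(x_k+\ep\varphi)}\le C.$$
By monotone convergence, $\int\varphi x_k^{-2}\,dt<\infty$. If $x_k(t_0)=0$ for some $t_0\neq t_k$, then $x_k^2\le C|t-t_0|$ because $x_k\in H^1$, and this integral diverges. This proves (i), and (ii) follows.

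Near an endpoint, a colliding pair or a remaining body is at positive distance from all other bodies. Its center of mass therefore has bounded acceleration. We may translate it by $\ep$ times any smooth function supported near that endpoint, with either sign of $\ep$. Recentering the resulting path does not increase the action. So the first variation vanishes, and its boundary term gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Only uniqueness remains. Along a Schubart orbit, near $t_k$,
$$\ddot x_k=-(m_k+m_{k+1})x_k^{-2}+O(1).$$
So $x_k$ is concave and monotone there, and $\frac12\dot x_k^2-(m_k+m_{k+1})/x_k$ has a finite limit. Hence $x_k=O(|t-t_k|^{2/3})$ and $\dot x_k=O(|t-t_k|^{-1/3})$.

Let $q,q'$ be Schubart orbits, and put $f=\ip{q-q'}{\dot q-\dot q'}$. Split $f$ into the contributions of the closing gaps and of the centers of mass in (iii). This shows that $f\to0$ at both endpoints. Since $U$ is convex where all gaps are positive,
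$$\dot f=|\dot q-\dot q'|^2+\ip{q-q'}{\nabla U(q)-\nabla U(q')}\ge|\dot q-\dot q'|^2 .$$
Thus $q-q'$ is constant. Its $k$-th gap vanishes at $t_k$, so $q=q'$.
\end{proof}

In the same way $\ip q{\dot q}\to0$ at both endpoints. The derivative of $\ip q{\dot q}$ is $K+E$, so $E<0$.

\begin{lm}\label{lm:mono}
For $N=3$, the gap $x_1$ of the Schubart orbit is nondecreasing and the gap $x_2$ is nonincreasing.
\end{lm}

\begin{proof}
Define $\hat q\in\Lambda$ by
$$\hat x_1(t)=\int_0^t|\dot x_1|\,ds,\qquad \hat x_2(t)=\int_t^{2T}|\dot x_2|\,ds.$$
Then $\hat x_k\ge x_k$, so $U$ does not increase. Neither does $K$, because
$$2(m_1+m_2+m_3)K=m_1m_2\dot x_1^2+m_2m_3\dot x_2^2+m_1m_3(\dot x_1+\dot x_2)^2$$
and $(|\dot x_1|-|\dot x_2|)^2\le(\dot x_1+\dot x_2)^2$. The Schubart orbit $q$ is the only minimizer, by Lemma \ref{lm:pull} and Theorem \ref{thm:unique}. Hence $\hat q=q$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

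From now on the masses are $(1,m,1)$ and $q$ is the Schubart orbit. Put
$$x=x_1,\qquad y=x_2,\qquad r=x+y,\qquad c=\frac1{m+1},\qquad w=y+cx.$$
Thus $cm=1-c$, and $w$ is the distance from the third body to the center of mass of the first two. We also write
$$u=-\dot y,\qquad z=-\dot w=u-c\dot x,\qquad F=\frac1{y^2}+\frac1{mr^2},\qquad \beta=\frac2{y^3}-\frac2{r^3}.$$
Then $\dot r=(1-c)\dot x-z$, and the equations of motion give
\begin{equation}\label{eq:motion}
\ddot x=-\frac{m+1}{x^2}+\frac1{y^2}-\frac1{r^2},\qquad
\ddot r=-\frac m{x^2}-\frac m{y^2}-\frac2{r^2},\qquad
\dot z=m(1+c)F .
\end{equation}
The kinetic energy is given by
\begin{equation}\label{eq:kin}
2K=(1-c)\dot x^2+\frac{\dot w^2}{1+c}=\frac{\dot r^2}2+\frac{m(\dot x-\dot y)^2}{2(m+2)} .
\end{equation}

Uniqueness implies $x(t)=y(2T-t)$. We choose the scale so that $x(T)=y(T)=1$, and set $v=\dot x(T)=u(T)$. Note that $\dot r(T)=0$, $z(0)=0$ and $z(T)=(1-c)v$.

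\begin{lm}\label{lm:basic}
On $(0,T]$ the following hold.
\begin{enumerate}
\item[(a).] $x\le1\le y$, $\ r\le2$, $\ \dot x\ge v>0$, $\ 0<z\le(1-c)\dot x$, and $0<u\le\dot x$.
\item[(b).] $mF\le mx^{-2}+r^{-2}\le-\ddot x<(m+1)x^{-2}$.
\item[(c).] $\dot F>\beta u>0$, and $v=(m+2)\int_0^TF\,dt$.
\item[(d).] $\frac d{dt}U(q)\le0$.
\end{enumerate}
\end{lm}

\begin{proof}
Lemma \ref{lm:mono} gives $x\le1\le y$, and (b) follows from \eqref{eq:motion}. Integrating $\dot z$ gives $z>0$ and the formula for $v$. Since $\ddot x<0$, we get $\dot x\ge v$. Since $\ddot r<0$, we get $\dot r\ge0$, which gives the rest of (a). Finally,
$$\dot F=\beta u+\frac{2(m+1)z}{mr^3},\qquad \frac{d}{dt}U=-m\Big(\frac{\dot x}{x^2}-\frac u{y^2}\Big)-\frac{\dot r}{r^2}. \qedhere$$
\end{proof}

We need two finer estimates, which are proved in Section \ref{sec:app}. Put
$$p=\frac1{x^2}+\frac{1-c^2}{w^2},\qquad \gamma=xw\Big(\frac1{y^3}-\frac1{r^3}\Big).$$

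\begin{lm}\label{lm:est}
On $(0,T]$ the following hold.
\begin{enumerate}
\item[(a).] For every $m>0$, $\ F(0)^{-1}-F^{-1}\le(1+c)x^2$.
\item[(b).] For $m\ge1$, $\ cv<1$ and $\ p+\ddot r/m+\gamma\dot r^2/m^2<0$.
\end{enumerate}
\end{lm}

The next lemma explains why four signs are enough.

\begin{lm}\label{lm:matrix}
Let $A=(a_{ij})$ be a real $2\times2$ matrix with $a_{11}a_{12}a_{21}a_{22}<0$. Then
\begin{equation}\label{eq:matrix}
\rho A^{-1}\rho A=\frac1{\det A}\begin{pmatrix}a_{11}a_{22}+a_{12}a_{21}&2a_{12}a_{22}\\2a_{11}a_{21}&a_{11}a_{22}+a_{12}a_{21}\end{pmatrix}
\end{equation}
is conjugate to a rotation by an angle in $(0,\pi)$.
\end{lm}

\begin{proof}
The numbers $a_{11}a_{22}$ and $a_{12}a_{21}$ have opposite signs, so the absolute value of their sum is less than $|\det A|$. The matrix \eqref{eq:matrix} thus has determinant $1$ and trace in $(-2,2)$.
\end{proof}

\subsection*{Perturbations along the line}

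We recall the classical description of a binary collision \cite{SM71}. A collinear solution with $x(0)=0<y(0)$ is determined by $w(0)$, $\dot w(0)$ and
$$e=\lim_{t\to0}\Big(\frac{\dot x^2}2-\frac{m+1}x\Big).$$
It is analytic in $t^{1/3}$ and in these data. Moreover $x=c_0t^{2/3}+O(t^{4/3})$, with $c_0$ independent of the data, and $w=w(0)+\dot w(0)t+O(t^2)$. Its energy is
\begin{equation}\label{eq:E}
E=(1-c)e+\frac{\dot w(0)^2}{2(1+c)}-\frac{m+1}{w(0)}.
\end{equation}
So on a regularized energy level, $\Sigma_0=\{x=0\}$ is a cross-section with coordinates $(w,\dot w)$. Near $q(T)$, the set $\Sigma_1=\{x=y\}$ is a cross-section with coordinates $(r,\dot r)$. Let $\Phi:\Sigma_0\to\Sigma_1$ be the analytic map given by the flow near our orbit.

Let $S(q_1,q_2,q_3)=(-q_3,-q_2,-q_1)$. This symmetry exchanges $x$ and $y$. Define $H:\Sigma_0\to\Sigma_0$ by following the flow until $y=0$ and then applying $S$. The map $H$ is analytic and area preserving, and $H^2$ is the Poincar\'e map of the orbit. If $q'(t)$ is a solution, so is $Sq'(-t)$. This gives $\Phi\rho H=\rho\Phi$, that is,
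\begin{equation}\label{eq:H}
H=\rho\Phi^{-1}\rho\Phi,\qquad M_\parallel=(DH)^2 .
\end{equation}

Vary the point of $\Sigma_0$, keeping the energy fixed and the collision at $t=0$. This gives a solution $\zeta=\dl q$ of the variational equation with
\begin{equation}\label{eq:dE}
\ip{\dot q}{\dot\zeta}=\ip{\nabla U}{\zeta}.
\end{equation}
Write $\xi=\dl x$ and $\eta=\dl y$. Near $t=0$ we have $\xi=O(t^{4/3})$ and $\dot\xi=O(t^{1/3})$. By Lemma \ref{lm:basic} we may define on $(0,T]$
$$\alpha=-\frac\xi{\dot x},\qquad \psi=\frac\eta u-\alpha=\frac zu\Big(\frac{\dl w}z-\alpha\Big),\qquad W=\dot x^2\dot\alpha=\ddot x\xi-\dot x\dot\xi .$$
Here $\alpha$ is the delay of $x$, and $\psi$ is the delay of $y$ relative to $x$.

Both $(\xi,\eta)$ and $(\dot x,-u)$ solve the linearization of the first equation in \eqref{eq:motion}, and $\partial\ddot x/\partial y=-\beta$. Hence
\begin{equation}\label{eq:W}
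\dot W=\beta u\dot x\,\psi,\qquad W(0^+)=-\dl e .
\end{equation}
By \eqref{eq:kin}, the relation \eqref{eq:dE} reads $z^2\frac d{dt}(\dl w/z)=-(1-c^2)W$. Also $\frac d{dt}(z/u)=c(\dot z\dot x-z\ddot x)/u^2$. Therefore
\begin{equation}\label{eq:psi}
zu\,\dot\psi=c(\dot z\dot x-z\ddot x)\,\psi-\Big(1-c^2+\frac{z^2}{\dot x^2}\Big)W .
\end{equation}

The varied solution reaches $\Sigma_1$ with the delay
$$\dl t=\frac{\eta(T)-\xi(T)}{2v}=\alpha(T)+\frac{\psi(T)}2.$$
We have $\xi+\eta=u\psi-\alpha\dot r$, while $\dot r(T)=0$ and $\dot u(T)=-\ddot r(T)/2$. So the variation of the point on $\Sigma_1$ is
\begin{equation}\label{eq:section}
\big(\xi+\eta,\ \dot\xi+\dot\eta+\ddot r\,\dl t\big)\big|_{t=T}=v\,\big(\psi(T),\dot\psi(T)\big).
\end{equation}
Let $\psi_1$ and $\psi_2$ correspond to $(\dl w,\dl\dot w)(0)=(1,0)$ and $(0,1)$. By \eqref{eq:section}, the columns of $D\Phi$ are $v(\psi_j,\dot\psi_j)(T)$.

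\begin{prop}\label{prop:long}
For every $m>0$,
$$\psi_1(T)>0,\qquad\dot\psi_1(T)<0,\qquad\psi_2(T)>0,\qquad\dot\psi_2(T)>0 .$$
\end{prop}

\begin{proof}
The functions $\psi_1,\psi_2$ are analytic in $t^{1/3}$. Their leading terms are positive multiples of $t^{1/3}$ and $t^{4/3}$, so both are positive and increasing for small $t>0$.

\emph{Step 1: $\psi_1>0$ on $(0,T]$.} The function $\ip\zeta{\dot\zeta}$ tends to $0$ as $t\to0$. Its derivative $|\dot\zeta|^2+D^2U(\zeta,\zeta)$ is positive by convexity. So $\ip\zeta{\dot\zeta}>0$ on $(0,T]$. At a zero of $\psi_1$ we would have $\zeta=-\alpha\dot q$. Then \eqref{eq:dE} and Lemma \ref{lm:basic}(d) would give
$$\ip\zeta{\dot\zeta}=-\alpha\ip{\nabla U}\zeta=\alpha^2\frac d{dt}U\le0,$$
a contradiction.

\emph{Step 2: $\dot\psi_1(T)<0$.} By \eqref{eq:E}, $\dl e<0$ for this variation. By \eqref{eq:W} and Step 1, $W>0$. As $\alpha(0^+)=0$, we get $\alpha>0$, and hence $\dl t>0$.

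Since $U$ is homogeneous of degree $-1$, the quantity
$$I(\zeta)=2\ip q{\dot\zeta}+\ip{\dot q}\zeta$$
has derivative $3(\ip{\dot q}{\dot\zeta}-\ip{\nabla U}\zeta)$ along any solution of the variational equation. So it is constant for our $\zeta$, and letting $t\to0$ gives $I(\zeta)=0$. Also $I(\dot q)=2E$. Now evaluate $I(\zeta+\dl t\,\dot q)$ at $t=T$, using the second expression in \eqref{eq:kin} and \eqref{eq:section}. Since $r(T)=2$, we obtain
$$2v\dot\psi_1(T)=2E\,\dl t<0 .$$

\emph{Step 3: an integral inequality.} Let $F_0=F(0)$. By Lemmas \ref{lm:basic}(b) and \ref{lm:est}(a),
$$(F-F_0)(-\ddot x)<F_0F\,(1+c)(m+1)=(m+2)F_0F .$$
Lemma \ref{lm:est}(a) also gives $F-F_0=O(x^2)$, so we may integrate by parts. With Lemma \ref{lm:basic}, for $0<t\le T$,
\begin{equation}\label{eq:int}
\begin{split}
\int_0^t\beta u\dot x\,ds\le\int_0^t\dot x\dot F\,ds&=\dot x(F-F_0)+\int_0^t(F-F_0)(-\ddot x)\,ds\\
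&<\dot x(F-F_0)+vF_0\le\dot xF .
\end{split}
\end{equation}

\emph{Step 4: $\dot\psi_2>0$ on $(0,T]$.} We have $c\dot z=(1-c^2)F$ and $-c\ddot x\ge(1-c)F\ge Fz/\dot x$. So wherever $\psi\ge0$, equation \eqref{eq:psi} gives
\begin{equation}\label{eq:psi2}
zu\,\dot\psi\ge\Big(1-c^2+\frac{z^2}{\dot x^2}\Big)\big(\dot xF\psi-W\big).
\end{equation}
For the second variation $\dl e=0$, so $W(0^+)=0$. Suppose that $t_*\in(0,T]$ is the first zero of $\dot\psi_2$. Then $0<\psi_2\le\psi_2(t_*)$ on $(0,t_*]$. By \eqref{eq:W} and \eqref{eq:int}, $W<\dot xF\psi_2$ at $t_*$. Now \eqref{eq:psi2} gives $\dot\psi_2(t_*)>0$, a contradiction. Thus $\dot\psi_2>0$ on $(0,T]$, and so $\psi_2(T)>0$.
\end{proof}

\subsection*{Perturbations across the line}

A displacement $Y=(Y_1,Y_2,Y_3)$ in a fixed direction perpendicular to the line satisfies, to first order,
$$\ddot Y_i=\sum_{j\ne i}m_j\frac{Y_j-Y_i}{|q_j-q_i|^3}.$$
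The segments of lengths $x,y,w$ are tilted by the angles
$$\varphi_x=\frac{Y_2-Y_1}x,\qquad\varphi_y=\frac{Y_3-Y_2}y,\qquad\varphi_w=\frac{y\varphi_y+cx\varphi_x}w .$$
Put
$$L=x^2\dot\varphi_x,\qquad\chi=\varphi_x-\varphi_w,\qquad b=\varphi_x-\varphi_y=\frac wy\chi .$$
These quantities do not change when a rotation is added to $Y$. The angular momentum is $J=(1-c)L+w^2\dot\varphi_w/(1+c)$, and a direct computation gives $\dot L=-xy(y^{-3}-r^{-3})b$. Hence
\begin{equation}\label{eq:trans}
\dot\chi=pL-\frac{(1+c)J}{w^2},\qquad\dot L=-\gamma\chi .
\end{equation}
At $t=T$ we have $p=2/(1+c)$, $w/y=1+c$ and $\frac d{dt}(w/y)=2cv$. So
\begin{equation}\label{eq:b}
b(T)=(1+c)\chi(T),\qquad\dot b(T)=2\big(L(T)+cv\chi(T)\big)-J .
\end{equation}

To pass through the collision, let $\Omega=\chi+c\dot xL$. Then
\begin{equation}\label{eq:Omega}
\dot\Omega=(p+c\ddot x)L-c\gamma\dot x\chi-\frac{(1+c)J}{w^2},\qquad
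p+c\ddot x=\frac{1-c^2}{w^2}+\frac c{y^2}-\frac c{r^2}>0 .
\end{equation}
Since $\gamma=O(x^2)$, the linear system for $(\Omega,L)$ has continuous coefficients at $t=0$. The regularized continuation of $Y$ is analytic in $t^{1/3}$, so it is the one for which $\Omega$ and $L$ are continuous. Time reversal acts on $(\Omega,L)(0)$ by $\rho$.

For $J=0$, let $\Psi$ be the linear map $(\Omega,L)(0)\mapsto(b,\dot b)(T)$. The symmetry $S$ exchanges $\varphi_x$ and $\varphi_y$, so it changes the sign of $b$. As in \eqref{eq:H}, following the flow for the time $2T$ and then applying $S$ acts on $(\Omega,L)$ by
\begin{equation}\label{eq:Hperp}
H_\perp=-\rho\Psi^{-1}\rho\Psi,\qquad\text{and}\qquad M_\perp=H_\perp^2 .
\end{equation}
Let $b_1,b_2,b_3$ correspond to the values $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ of $(\Omega(0),L(0),J)$. The columns of $\Psi$ are $(b_j,\dot b_j)(T)$ for $j=1,2$.

\begin{prop}\label{prop:trans}
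For every $m>0$, we have $b_1(T)>0$, $\dot b_1(T)>0$ and $\dot b_3(T)<0$. For $m\ge1$, we have $b_2(T)<0$ and $\dot b_2(T)>0$.
\end{prop}

\begin{proof}
We use the elementary fact that a linear system in the plane with nonnegative off-diagonal coefficients and nonnegative source terms preserves the open positive quadrant.

\emph{Step 1: $b_1$ and $b_3$.} Let $k=xz/m$ and $\Theta=L+k\chi$. Then $k(T)=cv$ and $\dot k=\dot xz/m+(1+c)xF$. Lemma \ref{lm:basic} gives $(1+c)x\le w\le(1+c)y$ and $z/m\le c\dot x$. Therefore
$$\gamma<\frac{xw}{y^3}\le(1+c)xF,\qquad pk^2\le\frac2{1+c}\,\frac{z^2}{m^2}\le\frac{\dot xz}m ,$$
so that $\dot k-\gamma-pk^2>0$. By \eqref{eq:trans},
\begin{align*}
\dot\chi&=-pk\chi+p\Theta-(1+c)J/w^2,\\
\dot\Theta&=(\dot k-\gamma-pk^2)\chi+pk\Theta-(1+c)kJ/w^2 .
\end{align*}
Both off-diagonal coefficients are positive.

Near $t=0$, $k$ is asymptotic to a positive multiple of $t^{5/3}$. For the first solution, $\chi\to1$ and $L=O(t^{7/3})$. So $\chi$ and $\Theta$ are positive for small $t$, and hence on $(0,T]$. For the third solution, $\chi$ is asymptotic to a negative multiple of $t$, and $L=O(t^{10/3})$. So $\chi$ and $\Theta$ are negative for small $t$, and hence on $(0,T]$. The claims follow from \eqref{eq:b}, which says that $\dot b(T)=2\Theta(T)-J$.

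\emph{Step 2: $b_2$.} Let $m\ge1$. Put $\sigma=\dot r/m=c\dot x-z/m\ge0$ and
$$\Xi=-\chi-\sigma L=\frac{zL}m-\Omega.$$
For $J=0$, equation \eqref{eq:trans} gives
$$\dot\Xi=-\gamma\sigma\,\Xi-(p+\dot\sigma+\gamma\sigma^2)L,\qquad\dot L=\gamma\,\Xi+\gamma\sigma L .$$
The coefficients are continuous on $[0,T]$. The off-diagonal ones are positive on $(0,T]$, by Lemma \ref{lm:est}(b). The second solution has $\Xi(0)=0$ and $L(0)=1$. Hence $\Xi>0$ and $L>0$ on $(0,T]$. It follows that $\chi<0$ there, and $b_2(T)<0$.

Now \eqref{eq:Omega} gives $\dot\Omega>0$, so $\chi(T)>-cvL(T)$. By \eqref{eq:b} and Lemma \ref{lm:est}(b),
$$\dot b_2(T)>2(1-c^2v^2)L(T)>0 . \qedhere$$
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Parts (a) and (b).} By Propositions \ref{prop:long} and \ref{prop:trans}, Lemma \ref{lm:matrix} applies to $D\Phi$ for every $m>0$, and to $\Psi$ for $m\ge1$. Both parts follow from \eqref{eq:H} and \eqref{eq:Hperp}.

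\emph{Part (c).} Let $e^{\pm i\theta(m)}$, with $0<\theta(m)<\pi$, be the eigenvalues of $DH$. They do not depend on the scale of the orbit. Fix the energy, and let $\Phi_2$ be the second component of $\Phi$. A solution of $\Phi_2(w,0)=0$ near our orbit extends by symmetry to a Schubart orbit. Proposition \ref{prop:long} gives $\partial_w\Phi_2\neq0$. By the implicit function theorem and Theorem \ref{thm:unique}, the orbit and $\theta$ depend analytically on $m$.

We claim that $\theta$ is not constant. Use $\sqrt{m+1}\,t$ as time. The first equation in \eqref{eq:motion} becomes $\ddot x=-x^{-2}+c(y^{-2}-r^{-2})$, and similarly for $y$. We fix the energy by
$$\frac Em=\frac{\dot x^2}2+\frac{\dot w^2}{2(1-c^2)}-\frac1x-\frac1y-\frac c{(1-c)r}=-1 .$$
The regularized system and $\Phi$ then extend analytically to $c=0$. At $c=0$ the gaps solve two independent Kepler problems, with energies
$$e_2=\frac{\dot w(0)^2}2-\frac1{w(0)},\qquad e_1=-1-e_2.$$
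On $\Sigma_1$ we then have $\dot r(\dot x-\dot y)=2(e_1-e_2)$. So at the point $(2,0)$ of $\Sigma_0$,
$$\Phi_2=0,\qquad\partial_w\Phi_2\neq0,\qquad\partial_{\dot w}\Phi_2=0 .$$
The first two relations show, as before, that this point is the limit of the Schubart orbits as $c\to0$. The third relation and formula \eqref{eq:matrix}, which holds for any invertible matrix, show that $\cos\theta(m)\to-1$ as $m\to\infty$. Since $\theta<\pi$, the claim follows.

Consequently $\theta(m)/2\pi$ is Diophantine for almost every $m$. R\"ussmann \cite{Ru02} proved that an elliptic fixed point of a real analytic area preserving map of the plane is Lyapunov stable if its rotation number satisfies the Bruno condition. Diophantine numbers satisfy this condition, and no twist hypothesis is needed. So for almost every $m$ the orbit is stable in its energy level. Nearby levels are rescaled copies of this one, with scale factors close to $1$. This proves (c).

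\emph{Part (d).} In the planar problem, fix the energy and the angular momentum $J$, reduce by rotations, and regularize the binary collisions. For small $J$, the states near the first collision at which $|q_2-q_1|$ is minimal along the flow form a four-dimensional symplectic cross-section. Call its symplectic form $\omega_J$. Let $H_J$ follow the flow until $|q_3-q_2|$ is minimal and then apply $S$. This is a symplectic map that depends analytically on $J$, and its square is the Poincar\'e map.

At the Schubart orbit, $DH_0=DH\oplus H_\perp$ and
$$\omega_0=\frac1{1+c}\,d\dot w\wedge dw+(1-c)\,dL\wedge d\Omega .$$
Since $1$ is not an eigenvalue, the fixed point continues uniquely and analytically in $J$.

Propositions \ref{prop:long} and \ref{prop:trans} give $\det D\Phi>0$ and $\det\Psi>0$. By \eqref{eq:matrix} and the minus sign in \eqref{eq:Hperp}, both $DH$ and $H_\perp$ have equal diagonal entries, a positive upper right entry and a negative lower left entry. Hence the quadratic form
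$$\zeta\mapsto\omega_J(\zeta,DH_J\zeta)$$
is positive definite for $J=0$, and therefore for small $J$. This form is invariant under $DH_J$. So $DH_J$ is conjugate to an orthogonal matrix, and the continued orbit is linearly stable.

It remains to exclude collisions. Reflection in the line changes the sign of $J$. So the derivative of the family at $J=0$ is a perpendicular displacement, and it solves \eqref{eq:trans} with $J=1$. Reflection combined with time reversal preserves $J$. By local uniqueness it preserves the continued orbit, which gives $\Omega(0)=0$ and $b(-t)=-b(t)$. Invariance under $H_J$ gives $b(t+2T)=-b(t)$. Thus $b(2T-t)=b(t)$, and $\dot b(T)=0$.

If $L(0)$ were zero, we would have $b=b_3$, which contradicts $\dot b_3(T)<0$. So for small $J\ne0$ the first pair has nonzero angular momentum at its closest approach, and it does not collide. By symmetry, neither does the second pair.
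\end{proof}

\section{Appendix}\label{sec:app}

Here we prove Lemma \ref{lm:est}, using only \eqref{eq:motion} and Lemma \ref{lm:basic}. We begin with a bound on $vT$.

Let $F_T=F(T)=1+\frac1{4m}$. Lemma \ref{lm:basic} gives $-\ddot x\ge m+\frac14=mF_T$ and $v\le(m+2)TF_T$. Hence
$$1=x(T)=vT+\int_0^Tt(-\ddot x)\,dt\ge vT+\frac{mF_TT^2}2\ge vT\Big(1+\frac m{2(m+2)}\Big).$$
Since $m/(m+2)=(1-c)/(1+c)$, this means
\begin{equation}\label{eq:vT}
vT\le\frac{2(1+c)}{3+c}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lm:est}(a)]
Let $w_0=w(0)$, so that $F(0)^{-1}=(1-c)w_0^2$. We write
\begin{equation}\label{eq:split}
\frac1{F(0)}-\frac1F=(1-c)(w_0^2-w^2)+\Big((1-c)w^2-\frac1F\Big)
\end{equation}
and estimate the two terms separately.

As $F$ increases, $z$ is convex, so $z\le(1-c)vt/T$. As $x$ is concave, $t\le Tx$. With \eqref{eq:vT} we get
$$w_0-w\le\frac{(1-c)vt^2}{2T}\le\frac{1-c^2}{3+c}\,x^2 .$$
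Taking $t=T$, where $w=1+c$, gives $w_0\le4(1+c)/(3+c)$. Therefore
\begin{equation}\label{eq:first}
(1-c)(w_0^2-w^2)\le2(1-c)w_0(w_0-w)\le\frac{8(1-c^2)^2}{(3+c)^2}\,x^2 .
\end{equation}

For the second term, use
$$w^2=(1-c)y^2+cr^2-c(1-c)x^2,\qquad\frac1F=\frac{(1-c)y^2r^2}{(1-c)r^2+cy^2}.$$
These give the identity
\begin{equation}\label{eq:second}
(1-c)w^2-\frac1F=c(1-c)^2(Q-1)\,x^2,\qquad Q=\frac{(r+y)^2}{(1-c)r^2+cy^2}.
\end{equation}

\emph{Case 1: $c\ge\frac12$.} The Cauchy--Schwarz inequality gives $Q\le1/(c(1-c))$. So \eqref{eq:second} is at most $x^2/2$, and \eqref{eq:first} is at most $18x^2/49$. Their sum is less than $x^2$.

\emph{Case 2: $c\le\frac12$.} Since $r\ge y$, the denominator of $Q$ is at least $(r^2+y^2)/2$, and $Q\le4$. We have
$$\frac{8(1-c^2)^2}{(3+c)^2}\le\frac89(1-c^2)\Big(1-\frac{2c}3+\frac{c^2}3\Big)\le\frac89-\frac{16c}{27},\qquad
3c(1-c)^2\le3c-\frac92c^2 .$$
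So \eqref{eq:split} is at most $x^2$ times
$$1+c-\frac19+\frac{38}{27}c-\frac92c^2\ \le\ 1+c-\frac19+\frac{722}{6561}\ <\ 1+c . \qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:est}(b)]
Now $c\le\frac12$ and $F_T\le\frac54$. By \eqref{eq:vT},
$$c^2v^2\le c^2(m+2)F_T\,vT\le c(1+c)\cdot\frac54\cdot\frac{2(1+c)}{3+c}\le\frac34\cdot\frac54\cdot\frac67<1 .$$

By \eqref{eq:motion}, the remaining claim is
\begin{equation}\label{eq:goal}
\frac{\gamma\dot r^2}{m^2}<\frac1{y^2}-\frac{1-c^2}{w^2}+\frac2{mr^2}.
\end{equation}
We have $0\le\dot r\le(1-c)\dot x$, $\dot r(T)=0$ and $y\ge1$. Hence
\begin{align*}
\dot r^2=2\int_t^T(-\ddot r)\dot r\,dt'&\le2(1-c)\int_x^1\Big(\frac m{\lambda^2}+m+\frac2{(1+\lambda)^2}\Big)d\lambda\\
&=2(1-c)(1-x^2)\Big(\frac mx+\frac1{(1+x)^2}\Big).
\end{align*}
Since $(1+x)^2\ge4x$, this gives
$$\frac{\dot r^2}{m^2}\le\frac{2cF_T(1-x^2)}x\le\frac{5c(1-x^2)}{2x}.$$

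Put $s=x/y\in(0,1]$, so that $s\le x$, $w=(1+cs)y$ and $r=(1+s)y$. The left side of \eqref{eq:goal} is at most
$$\frac{5c}{2y^2}(1+cs)(1-s^2)\Big(1-\frac1{(1+s)^3}\Big)=\frac{c(1+cs)}{r^2}\cdot\frac52s(3-2s^2-s^3).$$
The right side equals
$$\frac c{y^2}\Big(\frac{2s+c(1+s^2)}{(1+cs)^2}+\frac2{(1-c)(1+s)^2}\Big)\ge\frac{c(1+cs)}{r^2}\Big(\frac{2s(1+s)^2}{(1+cs)^2}+2\Big).$$
Here we used $1+s^2\ge2s^2$ and $(1-c)(1+cs)\le1$. Moreover $(1+s)/(1+cs)\ge1+s/3$. So it suffices to check that
$$\frac{15}2s-5s^3<2+2s+\frac43s^2 .$$
As $s^3\ge\frac34s-\frac14$, this follows from $\frac74s-\frac43s^2\le\frac{147}{256}<\frac34$.
\end{proof}

\end{document}
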